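\documentclass[12pt,reqno]{article}
\title{Uniformization of the hyperbolic Brownian plane\\ and the speed of its Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bL}{\mathbf L}
\newcommand{\bS}{\mathbf S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\sB}{\mathsf B}
\newcommand{\QD}{\mathrm{QD}^{\bullet}}
\newcommand{\dH}{d_{\mathbb H}}
\newcommand{\vH}{\mathrm{vol}_{\mathbb H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

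\begin{document}
\maketitle

\begin{abstract}
We determine the conformal structure of the hyperbolic Brownian plane, the near-critical scaling limit of the stochastic hyperbolic triangulations. It is the unit disc, carrying the $\sqrt{8/3}$-Liouville quantum gravity metric of a Liouville field with boundary value $+\infty$. We deduce that Brownian motion on this surface has a deterministic speed, which is at least $2\sqrt2\pi/5$, and that its speed in the Poincar\'e metric is exactly $8\pi/5$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Random triangulations with a domain Markov property come in one parameter families, both in the half plane \cite{AR} and in the plane \cite{Cur}. Past a critical value of the parameter they are hyperbolic, and simple random walk on them has positive speed. This is due to Angel, Nachmias and Ray \cite{ANR} in the half plane and to Curien \cite{Cur} in the plane. One of the questions in \cite{ANR} is what happens to the speed as the parameter approaches its critical value.

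The geometry of this regime is described by the \textbf{hyperbolic Brownian plane} $\cP^h$, which Budzinski \cite{Bud} obtained as the near-critical scaling limit of the full plane maps. It is defined as a metric measure space, whereas diffusion on a surface is governed by its conformal structure. For the Brownian sphere, disc and plane this structure was found by Miller and Sheffield \cite{MS1,MS2,MS3}, who identified them with Liouville quantum gravity (LQG) surfaces. Their work applies to bounded pieces of $\cP^h$ by absolute continuity. However, the law of $\cP^h$ is singular with respect to that of the Brownian plane, and local information does not even decide whether Brownian motion on it is transient. In this paper we find the global uniformization.

Let $\gamma=\sqrt{8/3}$ and let $h$ be the zero boundary Gaussian free field in the unit disc $\D$. Write $A_\phi$ and $D_\phi$ for the LQG area measure and metric of a field $\phi$ (see Section~\ref{sec:lqg}). For $c\in\R$, let $\bP_c$ be the probability measure obtained from the law of
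\[
\phi(x)=h(x)+c+\gamma\log\frac1{|x|}
\]
by reweighting with $\exp(-2A_\phi(\D))$.

\begin{thm}\label{T:main}
There is a probability measure $\bP$ on fields in $\D$ such that, as $c\to\infty$, the measures $\bP_c$ converge to $\bP$ in total variation on every disc $r\D$ with $r<1$. Under $\bP$, the pointed metric measure space $(\D,D_\phi,A_\phi,0)$ has the law of the hyperbolic Brownian plane.
\end{thm}

Brownian motion $(Z_t)$ on $\cP^h$ is the diffusion associated with the Dirichlet form $\frac12\int|\nabla f|^2$ on $L^2(A_\phi)$, that is, Liouville Brownian motion \cite{GRV}. Its trajectories are intrinsic to the metric measure space: by \cite{GMS} and local absolute continuity, they are the limits of random walks on Poisson--Voronoi tessellations. Theorem~\ref{T:main} shows that $Z$ is transient and that its Poisson and Martin boundaries are the unit circle. It also gives quantitative information. Let $\dH$ be the Poincar\'e metric of curvature $-1$ on $\D$.

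\begin{thm}\label{T:speed}
Let $Z$ be Brownian motion on $\cP^h$ started at the root. There is a deterministic $s\in[2\sqrt2\pi/5,\infty)$ such that almost surely
\[
\lim_{t\to\infty}\frac{D_\phi(0,Z_t)}{t}=s
\qquad\text{and}\qquad
\lim_{t\to\infty}\frac{\dH(0,Z_t)}{t}=\frac{8\pi}{5}.
\]
Moreover, given the surface and $Z_t$, the probability of visiting the metric unit ball around the root after time $t$ is almost surely $\exp(-(8\pi/5+o(1))t)$.
\end{thm}

\subsection{The hyperbolic Brownian plane}

Let $\cP$ be the Brownian plane \cite{CLG1}, and let $\E_\cP$ denote expectation for its law. We write $\sB_r$ for the closed ball of radius $r$ around the root, viewed as a pointed metric measure space. The \textbf{hull} $K_r$ is the union of $\sB_r$ with the bounded components of its complement. Its volume is denoted $V_r$, and its \textbf{perimeter} is the limit in probability
\begin{equation}\label{eq:perim}
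P_r=\lim_{\eps\to0}\eps^{-2}\,\mathrm{vol}(\sB_{r+\eps}\setminus K_r).
\end{equation}
Let $\mathbb T_\lambda$, $0<\lambda\le\lambda_c$, be the stochastic hyperbolic triangulations of the plane with loops allowed.

\begin{thm}[{\cite[Theorem 1 and Corollary 1]{Bud}}]\label{T:bud}
If $\lambda_n=\lambda_c(1-\frac{2}{3n^4})$, then $\mathbb T_{\lambda_n}$, with distances divided by $n$ and mass $1/(3n^4)$ at each vertex, converges in law to $\cP^h$ in the local Gromov--Hausdorff--Prokhorov topology. For every nonnegative function $F$ of the hull $K_{r/2}$ with its induced metric,
\[
\E_{\cP^h}[F]=\E_{\cP}\big[F\,e^{-2V_r}f_*(P_r)\big],\qquad f_*(p)=e^{p}\int_0^1e^{-3px^2}\,dx .
\]
In $\cP^h$, almost surely $V_r=O(e^{2\sqrt2\,r})$ as $r\to\infty$.
\end{thm}

\subsection{About the proofs}

If the logarithmic singularity is left out, the fields converge as $c\to\infty$ to a M\"obius invariant field. This corresponds to Liouville theory on the pseudosphere, introduced in physics by A.~and Al.~Zamolodchikov \cite{ZZ}. Sending the boundary value to infinity is a classical way to obtain the Poincar\'e metric from the Liouville equation. The correlation inequalities that we use for the random version have been applied to exponential interactions since \cite{AHK}. For us this limit is a preliminary step.

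The main step is to show that the limit has a domain Markov property for metric hulls. The field is Markov when the conformal structure is held fixed, but that is not enough. Replacing a hull by another one with the same perimeter changes the uniformizing map everywhere, and acts on the unit circle by a diffeomorphism. We therefore compare $\bP$ with the quantum disc, for which the Markov property of hulls is known. The two measures are mutually singular, but on a compact set one has a density with respect to the other. We show that this density is $e^{-2\,\mathrm{area}}$ times a \emph{conformal invariant of the complementary annulus}. There are two reasons for this. First, a diffeomorphism of the circle changes the boundary value by a bounded amount, which is forgotten as $c\to\infty$. This gives invariance up to a constant factor. Second, that factor is a character of the group of analytic circle diffeomorphisms, and this group is simple by a theorem of Herman \cite{Her}.

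It follows that hulls under $\bP$ have density $e^{-2V_r}f(P_r)$ with respect to the Brownian plane, for some unknown $f$. As in the discrete classification theorems of \cite{AR,Cur}, only one $f$ is consistent with total mass one. Determining an unknown weight in LQG from exact formulas for Brownian surfaces is also the strategy of Ang, Remy and Sun \cite{ARS2} for the modulus of the Brownian annulus.

Theorem~\ref{T:speed} then comes from ergodic theory, since M\"obius invariance forces the value of the mean area per unit of hyperbolic area. Its closest discrete relative is the theorem of \cite{AHNR} that random walk on a circle packed unimodular hyperbolic triangulation has positive speed in the Poincar\'e metric. There the value of the speed is not explicit.

\paragraph{Conventions:} We put $Q=2/\gamma+\gamma/2$, $\xi=\gamma/4$ and $\mu=2$, so that $Q/\gamma=5/4$. The letter $C$ stands for finite positive constants, not always the same. We write $B\Subset B'$ if $\overline B$ is a compact subset of $B'$.

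\paragraph{Organization:} Section~\ref{sec:back} collects the results we quote. In Section~\ref{sec:limit} we take the limit $c\to\infty$ and show that the resulting metric is complete. Theorem~\ref{T:main} is proved in Section~\ref{sec:markov} and Theorem~\ref{T:speed} in Section~\ref{sec:speed}. Section~\ref{sec:open} contains a consistency check and some questions.

\section{Background}\label{sec:back}

\subsection{Liouville quantum gravity}\label{sec:lqg}

For a domain $B$, let $h_B$ be the zero boundary free field, with covariance $G_B(x,y)=-\log|x-y|+O(1)$. If $B$ is simply connected, $R_B(x)$ is its conformal radius at $x$. We write $G=G_\D$, and $\cF_B$ for the $\sigma$-field generated by the field in $B$. All our fields are locally absolutely continuous with respect to a free field, apart from a possible singularity $\gamma\log(1/|x|)$ at the origin.

The \textbf{area measure} is $A_\phi=\lim_{\eps\to0}\eps^{\gamma^2/2}e^{\gamma\phi_\eps(x)}dx$, where $\phi_\eps$ is the circle average. We have $\E A_{h_B}(dx)=R_B(x)^{\gamma^2/2}dx$. The $A_{h_B}$-mass of a nonempty open set has all negative moments, and $|x|^{-\alpha\gamma}$ is a.s.\ $A_h$-integrable for $\alpha<Q$. See \cite{BP,RV}.

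The \textbf{metric} $D_\phi$ is a length metric inducing the Euclidean topology \cite{MS2,DFGPS,GM1}. It is local: the internal metric of an open set is determined by the field in that set. Adding a continuous function $f$ to the field multiplies the length element by $e^{\xi f}$. For $h_B$, the diameter of a closed disc in the internal metric of a larger disc $B'\Subset B$ has finite mean \cite{DFGPS}. Locally, $D_\phi$ is a limit in probability of constant multiples of the metrics $e^{\xi\,\phi*k_\eps}|dx|$, with compactly supported kernels $k_\eps\ge0$. Hence $D_\phi\le D_{\phi'}$ whenever two such fields are coupled so that $\phi\le\phi'$ as distributions.

For a conformal map $\Phi$, put
\[
\Phi\cdot\phi=\phi\circ\Phi^{-1}+Q\log|(\Phi^{-1})'| .
\]
Then $\Phi$ carries $(A_\phi,D_\phi)$ to $(A_{\Phi\cdot\phi},D_{\Phi\cdot\phi})$ \cite{BP,GM2}. A \textbf{quantum surface} is a domain with a field, possibly with marked points, modulo this action. We normalize $D_\phi$ so that the unit area quantum sphere is the unit volume Brownian sphere \cite[Theorem 1.4]{MS2}, in the normalization of \cite{CLG1,CLG2}.

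\subsection{Liouville measures and correlation inequalities}

For a round disc $B$ and a harmonic function $u$ on $B$, let
\[
I_B(u)=\int_Be^{\gamma u}R_B^{\gamma^2/2}\,dx,\qquad \mathcal Z_B(u)=\E\exp\big(-\mu A_{h_B+u}(B)\big).
\]
By Jensen's inequality, $\mathcal Z_B(u)\ge e^{-\mu I_B(u)}$. If $I_B(u)<\infty$, let $\nu_B^u$ be the law of $\phi=h_B+u$ reweighted by $e^{-\mu A_\phi(B)}/\mathcal Z_B(u)$. We abbreviate $\nu^u=\nu^u_\D$, and identify a continuous function on $\partial\D$ with its harmonic extension. A M\"obius map $\Phi$ sends $\nu_B^u$ to $\nu_{\Phi(B)}^{\Phi\cdot u}$.

Let $H_B\phi$ be the harmonic extension to $B$ of the values of $\phi$ on $\partial B$. The Markov property of the free field shows that $\nu^u$ has the \textbf{Gibbs property}: if $B_1,\dots,B_n\Subset\D$ are discs with disjoint closures, then given the field outside them, the fields inside them are independent with laws $\nu_{B_i}^{H_{B_i}\phi}$.

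We write $\preceq$ for stochastic domination, where distributions are ordered by testing against nonnegative functions.

\begin{lemma}\label{L:ineq}
Let $u\le u'$ be harmonic in a disc $B$, with $I_B(u')<\infty$.
\begin{enumerate}
\item[(i)] If $u$ and $u'$ are continuous on $\overline B$, then $\nu_B^u\preceq\nu_B^{u'}$.
\item[(ii)] The law of $\phi-u'$ under $\nu_B^{u'}$ is dominated by the law of $\phi-u$ under $\nu_B^u$, which is dominated by the law of $h_B$.
\item[(iii)] Let $\varrho,\varrho_1,\dots,\varrho_k$ be compactly supported signed measures of finite energy, and let $F$ be a smooth function of $(\phi(\varrho_i))_{i\le k}$ with bounded gradient. Under $\nu_B^u$,
\[
\E\, e^{\phi(\varrho)-\E\phi(\varrho)}\le e^{G_B(\varrho,\varrho)/2},\qquad
\Var F\le\E\sum_{i,j}\partial_iF\,\partial_jF\,G_B(\varrho_i,\varrho_j).
\]
\item[(iv)] The function $t\mapsto-\log\mathcal Z_B(u+t)$ is convex.
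\end{enumerate}
\end{lemma}

\begin{proof}
Consider the discrete free field on $B\cap\eps\mathbb Z^2$ with boundary values $u$. Reweight it by $\exp(-\mu\sum_xw_\eps(x)e^{\gamma\phi(x)})$, where $w_\eps(x)=\eps^2R_B(x)^{\gamma^2/2}e^{-\gamma^2\Var\phi(x)/2}$. The density consists of ferromagnetic pair interactions and single site factors, so the FKG inequality holds \cite{Pre}. Raising the boundary values multiplies the density by an increasing function. The discrete field and the sum converge jointly in law to $h_B+u$ and its area \cite{RV,Sh}, and the weight is a bounded continuous function of the sum. This proves (i).

The same argument shows that the law of $h_B$ reweighted by $\exp(-\int w\,dA_{h_B})$ is stochastically decreasing in the bounded continuous function $w\ge0$. Taking $w=\mu(e^{\gamma u}\wedge M)$ and letting $M\to\infty$ gives (ii).

Finally, expand $h_B$ in an orthonormal basis of smooth functions. The conditional expectation of $A_{h_B+u+t}(B)$ given the first $n$ Gaussian coefficients is an integral of exponentials of affine functions of these coefficients and $t$. It is therefore jointly convex in them. With this variable in place of the area, (iv) is Pr\'ekopa's theorem, and (iii) consists of the sub-Gaussian and Poincar\'e inequalities for a log-concave perturbation of a Gaussian measure \cite{BGL}. Let $n\to\infty$ and use martingale convergence.
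\end{proof}

\subsection{Quantum discs and Brownian surfaces}\label{sec:discs}

Let $h^N$ be the free boundary field in $\D$ with covariance $-\log|x-y|-\log|1-x\bar y|$. Define two $\sigma$-finite measures:
\begin{align*}
\bL&:\ \text{the law of $h^N+a$, with $a$ distributed as $e^{-Qa}\,da$,}\\
\bL^\bullet&:\ \text{the law of $h^N+\gamma\log(1/|x|)+a$, with $a$ distributed as $e^{(\gamma-Q)a}\,da$.}
\end{align*}
Call $B\Subset\D$ \textbf{admissible} if it is a Jordan domain with analytic boundary. Note that $a$ is the average of the field on $\partial\D$. By the Markov property and Girsanov's theorem, under $\bL$ and given $\cF_B$, the field in $\D\setminus\overline B$ is
\begin{equation}\label{eq:neumann}
N_B\phi+\text{(a free field which is zero on $\partial B$ and free on $\partial\D$)}.
\end{equation}
Here $N_B\phi$ is harmonic in $\D\setminus\overline B$, agrees with $\phi$ on $\partial B$, and has outward normal derivative $-Q$ on $\partial\D$. The same holds under $\bL^\bullet$ if $0\in B$.

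Let $\QD_\ell$ be the probability law of the quantum disc with boundary length $\ell$, weighted by its area and marked at a point sampled from the area measure. We use the unit of length for which $\ell$ is the perimeter of the corresponding Brownian disc. The area is then $\ell^2Y$, where $Y$ has density proportional to $y^{-3/2}e^{-1/(2y)}$.

\begin{prop}[{\cite[Theorem 3.4]{ARS}}, transported to $\D$]\label{P:ars}
Under $\bL^\bullet$, the quantum surface $(\D,\phi,0)$ has law $C\int_0^\infty\ell^{-3/2}\,\QD_\ell\,d\ell$.
\end{prop}

Let $\bS$ be the infinite measure on doubly marked quantum spheres $(S,x,y)$, and write $d$ for their metric. We have $\bS(\mathrm{area}\ge v)=Cv^{-1/2}$. Given its area, $S$ is a Brownian sphere with two independent uniform points. If $d(x,y)>r$, the hull $K_r$ around $x$ is the complement of the component of $S\setminus\sB_r$ containing $y$. Define $V_r$ and $P_r$ as before, and put $T_r=(\sB_{r/3},V_r,P_r)$.

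\begin{prop}[\cite{MS1,MS2}]\label{P:ms}
Under $\bS(\,\cdot\mid d(x,y)>r)$, conditionally on $T_r$, the pointed quantum surface $(S\setminus K_r,y)$ has law $\QD_{P_r}$.
\end{prop}

This is the Markov property of the metric exploration of the quantum sphere. See also \cite{LG1,LG2} for the statement about metric measure spaces, and \cite{MS3} for the fact that a Brownian disc determines its quantum surface.

\begin{lemma}\label{L:plane}
There is a constant $C$ such that for all $r>0$ and $F\ge0$,
\[
\E_\cP[F(T_r)]=C\,\bS\big[F(T_r)\,P_r\,;\,d(x,y)>r\big].
\]
\end{lemma}

\begin{proof}
By the local coupling of a large Brownian sphere with the Brownian plane \cite[Theorem 1]{CLG1}, the law of $T_r$ under $\bS(\,\cdot\mid\mathrm{area}\ge v)$ converges in total variation, as $v\to\infty$, to its law in $\cP$. By Proposition~\ref{P:ms}, its density with respect to $\bS$ on $\{d(x,y)>r\}$ is $Cv^{1/2}$ times the probability that $Y\ge(v-V_r)/P_r^2$. This converges pointwise to a constant multiple of $P_r$.
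\end{proof}

In $\cP$, the variable $P_r$ has the Gamma law with parameter $3/2$ and mean $r^2$ \cite[Proposition 1.2]{CLG2}. Combining this with the conditional Laplace transform of $V_r$ in \cite[Theorem 1.4]{CLG2} gives, for measurable $f\ge0$,
\begin{equation}\label{eq:laplace}
\E_\cP\big[e^{-2V_r}f(P_r)\big]=C\,\frac{\cosh(\sqrt2\,r)}{\sinh^3(\sqrt2\,r)}\int_0^\infty p^{1/2}f(p)\,e^{-p\,(3\coth^2(\sqrt2\,r)-2)}\,dp .
\end{equation}

\section{Infinite boundary values}\label{sec:limit}

\subsection{The limiting field}

Let $\vH=4(1-|x|^2)^{-2}dx$ denote hyperbolic area.

\begin{prop}\label{P:limit}
There is a probability measure $\nu$ such that for every continuous $u$ on $\partial\D$ and every $r<1$, we have $\nu^{c+u}\to\nu$ in total variation on $\cF_{r\D}$ as $c\to\infty$. On $\cF_{r\D}$, the measure $\nu$ is equivalent to the law of $h$. It has the Gibbs property, satisfies Lemma~\ref{L:ineq}(iii) with $G_B=G$, and is invariant and ergodic under the M\"obius group of $\D$. Finally,
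\begin{equation}\label{eq:meanarea}
\nu[A_\phi(dx)]=\frac{Q}{2\pi\gamma\mu}\,\vH(dx)=\frac5{16\pi}\,\vH(dx).
\end{equation}
\end{prop}

\begin{proof}
\emph{The mean stays bounded.} Let $m_c$ be the mean of $\phi$ under $\nu^c$. Gaussian integration by parts gives $m_c(x)=c-\gamma\mu\int G(x,y)\,\nu^c[A_\phi(dy)]$. Thus $m_c$ is continuous and
\begin{equation}\label{eq:SD}
\Delta m_c=2\pi\gamma\mu\,\nu^c[A_\phi].
\end{equation}
A M\"obius map $\Phi$ of $\D$ with $\Phi(x)=0$ sends $\nu^c$ to $\nu^{c+\Phi\cdot0}$, and $|\Phi\cdot0|\le L:=Q\,\dH(0,x)$. By Lemma~\ref{L:ineq}(i),
\begin{equation}\label{eq:sandwich}
m_{c-L}(0)\le m_c(x)+Q\log(1-|x|^2)\le m_{c+L}(0).
\end{equation}
By parts (i) and (ii) of that lemma, $m:=m_c(0)$ is a nondecreasing $1$-Lipschitz function of $c$. Hence $m_c-m$ is bounded on compact sets, uniformly in $c$.

Fix a disc $B\Subset\D$. Testing \eqref{eq:SD} against a bump function gives $\nu^c[A_\phi(B)]\le C$. For $x\in B$, the variable $H_B\phi(x)$ is the integral of $\phi$ against a probability measure on $\partial B$ of energy $\log(R_\D(x)/R_B(x))$. Lemma~\ref{L:ineq}(iii) therefore gives
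\begin{equation}\label{eq:expmom}
\nu^c\big[e^{\pm\gamma(H_B\phi(x)-m)}\big]\le C\,R_B(x)^{-\gamma^2/2}.
\end{equation}
These constants depend only on $B$.

Take $B=\frac12\D$. By Markov's inequality, the Gibbs property and the subharmonicity of $e^{-\gamma H_B\phi}$, for each $c$ there is a harmonic function $w$ on $B$ with
\[
I_B(w-m)\le C,\qquad w\ge m-C\ \text{ on }\tfrac14\D,\qquad \nu_B^w[A_\phi(B)]\le C.
\]
The convex function $\Lambda(t)=-\log\mathcal Z_B(w-m+t)$ satisfies $\Lambda(0)\le C$ and $\Lambda'(m)=\gamma\mu\,\nu_B^w[A_\phi(B)]\le C$. So $\Lambda(m)\le C(1+m)$ if $m\ge0$. On the other hand, negative moments of the area give, for every $p>0$,
\[
e^{-\Lambda(m)}\le\E\exp\big(-\mu e^{\gamma(m-C)}A_{h_B}(\tfrac14\D)\big)\le C_p\,e^{-p\gamma m}.
\]
Taking $p$ large shows that $m_c(0)$ is bounded above. It thus increases to a finite limit $m_\infty$, and by \eqref{eq:sandwich},
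\begin{equation}\label{eq:mean}
m_c(x)\uparrow m_\infty-Q\log(1-|x|^2).
\end{equation}

\emph{Convergence.} Fix $B=r\D$ and $r'<r$. We have $\nu^{c-\|u\|_\infty}\preceq\nu^{c+u}\preceq\nu^{c+\|u\|_\infty}$. In particular the mean under $\nu^{c+u}$ is locally bounded as $c\to\infty$, so \eqref{eq:expmom} holds for $\nu^{c+u}$ with $m$ replaced by $0$. The laws of $H_B\phi$ are therefore tight for locally uniform convergence. By monotonicity they converge, and the limit does not depend on $u$.

Along any sequence $c_n\to\infty$, realize this convergence almost surely, as $H_n\to H$. By \eqref{eq:expmom}, the expected contribution to $I_B(H_n)$ of an $\eps$-neighbourhood of $\partial B$ is at most $C\eps$. Hence
\begin{equation}\label{eq:L1}
\int_B|e^{\gamma H_n}-e^{\gamma H}|\,R_B^{\gamma^2/2}\,dx\to0
\end{equation}
in probability, and we may assume almost surely.

Now condition on these functions. Let $\chi\in C_c^\infty(B)$ equal $1$ on $r'\D$, and put $H_n'=H+\chi(H_n-H)$. By the Cameron--Martin theorem, $h_B+H_n'$ converges to $h_B+H$ in total variation, and this remains true after reweighting by $e^{-\mu A_\phi(B)}$. The fields $h_B+H_n$ and $h_B+H_n'$ agree on $r'\D$, and by \eqref{eq:L1} the difference of their total areas tends to $0$ in $L^1$. So $\nu_B^{H_n}\to\nu_B^H$ in total variation on $\cF_{r'\D}$. By the Gibbs property, $\nu^{c+u}$ converges on $\cF_{r'\D}$ to the mixture $\E\,\nu_B^H$, which is equivalent there to the law of $h$. These limits are consistent and define $\nu$.

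\emph{Properties.} The Gibbs property and Lemma~\ref{L:ineq}(iii) pass to the limit, and the mean of $\phi$ under $\nu$ is the limit in \eqref{eq:mean}. Integrating by parts conditionally on the field outside a disc gives \eqref{eq:SD} for $\nu$, and this is \eqref{eq:meanarea}. Invariance holds because $\nu^c$ and $\nu^{c+\Phi\cdot0}$ have the same limit.

For ergodicity, let $F$ be bounded and as in Lemma~\ref{L:ineq}(iii). Choose M\"obius maps $\Phi_1,\dots,\Phi_n$ with the points $\Phi_i^{-1}(0)$ sufficiently far apart. Since $G$ is M\"obius invariant and tends to $0$ at large hyperbolic distance, the variance of $\frac1n\sum_iF(\Phi_i\cdot\phi)$ is at most $C/n$. So an invariant event is uncorrelated with every such $F$, and is trivial.
\end{proof}

We now insert the root. Let $\sigma$ be the uniform probability measure on the circle of radius $1/2$, and let $g(x)=\gamma\log^+(1/(2|x|))$. Then $\gamma G\sigma+g=\gamma\log(1/|x|)$, so by Girsanov's theorem $\bP_c[F]$ is proportional to
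\begin{equation}\label{eq:root}
\nu^c\Big[F(\phi+g)\,\exp\Big(\gamma\phi(\sigma)-\mu\int(e^{\gamma g}-1)\,dA_\phi\Big)\Big].
\end{equation}
The weight depends only on the field in the closure of $\frac12\D$. It is positive because $\gamma<Q$. It is at most $e^{\gamma\phi(\sigma)}$, which stays bounded in $L^2(\nu^c)$ as $c\to\infty$. This proves the first assertion of Theorem~\ref{T:main}, with $\bP$ given by \eqref{eq:root} with $\nu$ in place of $\nu^c$. In particular, under $\bP$ the law of $\phi-g$ is equivalent to $\nu$.

\subsection{Completeness}

\begin{prop}\label{P:complete}
Under $\nu$ and under $\bP$, almost surely $\liminf_{|x|\to1}D_\phi(0,x)/\dH(0,x)>0$. In particular, closed metric balls are compact subsets of $\D$.
\end{prop}

\begin{proof}
Since $g\ge0$, it suffices to consider $\nu$. Let $\cX$ be a maximal $1$-separated set for $\dH$. Call $x\in\cX$ \textbf{$\delta$-bad} if the hyperbolic circles of radii $1$ and $2$ around $x$ are at $D_\phi$-distance less than $\delta$. We claim that for every $\eps>0$ there is $\delta>0$ such that
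\begin{equation}\label{eq:bad}
\nu(x_1,\dots,x_n\text{ are all $\delta$-bad})\le\eps^n
\end{equation}
whenever the $x_i$ are at mutual hyperbolic distances at least $10$.

Let $B'\subset B$ be the hyperbolic discs of radii $3$ and $4$ around $0$. Let $\Phi_i$ be a M\"obius map sending $x_i$ to $0$, and put
\[
u_i=H_B(\Phi_i\cdot\phi),\qquad J_i=I_B(u_i)+\int_{B'}e^{-\gamma u_i}\,dx.
\]
Given the field outside the discs $\Phi_i^{-1}(B)$, the fields $\Phi_i\cdot\phi$ in $B$ are independent with laws $\nu_B^{u_i}$. If $J_i\le M$, then $\mathcal Z_B(u_i)\ge e^{-\mu M}$, and by subharmonicity $u_i\ge-C(M)$ on the hyperbolic disc of radius $2$. For $\delta$ small in terms of $M$, the conditional probability that $x_i$ is bad is then at most $1/M$. So the left side of \eqref{eq:bad} is at most $M^{-n}\nu[\prod_i(1+J_i)]$.

It remains to bound this expectation by $C^n$. After expanding the product, it is enough to show that for all $n$, all $y_i\in B$ and all signs,
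\begin{equation}\label{eq:multi}
\nu\Big[\exp\Big(\gamma\sum_{i=1}^n\pm u_i(y_i)\Big)\Big]\le C^n\prod_{i=1}^nR_B(y_i)^{-\gamma^2/2}.
\end{equation}
We apply Lemma~\ref{L:ineq}(iii). The means of the $u_i(y_i)$ are uniformly bounded, by invariance. The diagonal terms of the energy give the product on the right. Since $G\asymp e^{-\dH}$ at distances at least $1$, the other terms add up to at most
\[
C\sum_{i\ne j}e^{-\dH(x_i,x_j)}\le C\iint_{U\times U}G\,d\vH\,d\vH\le C\,\vH(U)\le Cn.
\]
Here $U$ is the union of the hyperbolic unit discs around the $x_i$, and the second inequality holds because the hyperbolic Laplacian has a spectral gap. This proves \eqref{eq:multi} and hence \eqref{eq:bad}.

Join two points of $\cX$ if their hyperbolic distance is at most $2$. This graph has bounded degree. Colour $\cX$ with a finite number $k$ of colours so that points of the same colour are at distance at least $10$. By \eqref{eq:bad}, the probability that some self-avoiding path with $n$ vertices, starting within distance $1$ of the origin, has at least $n/2$ bad vertices is at most $C^n\eps^{n/(2k)}$. We choose $\eps$ to make this summable, so that almost surely there is no such path for large $n$.

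Now take any curve from $0$ to a distant point $x$. The points of $\cX$ within distance $1$ of the curve contain a self-avoiding path, starting within distance $1$ of the origin, with $n\ge\dH(0,x)/2-1$ vertices. At least $n/(2k)$ of these are not bad and share a colour. The curve crosses the disjoint annuli around them, so its length is at least $\delta n/(2k)$.
\end{proof}

\section{The domain Markov property}\label{sec:markov}

\subsection{Comparison with the quantum disc}

If $B$ and $\widetilde B$ are admissible, an \textbf{exterior map} from $B$ to $\widetilde B$ is a conformal map between the annuli outside them in $\D$ which takes the unit circle to itself. By reflection it extends conformally across both boundary curves.

\begin{lemma}\label{L:invariant}
For admissible $B$, the density of $\nu$ with respect to $\bL$ on $\cF_B$ has the form $e^{-\mu A_\phi(B)}W_B(\phi)$, where $W_B\in(0,\infty)$ depends only on the values of $\phi$ on $\partial B$. If $\Phi$ is an exterior map from $B$ to $\widetilde B$, then
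\[
W_{\widetilde B}(\Phi\cdot\phi)=W_B(\phi)\qquad\text{$\bL$-almost everywhere.}
\]
\end{lemma}

\begin{proof}
\emph{Finite boundary values.} Let $u$ be smooth on $\partial\D$ and let $\Omega=\D\setminus\overline B$. Let $f^u$ be the harmonic function in $\Omega$ which equals $\phi$ on $\partial B$ and $u$ on $\partial\D$. We first compare the law of $h+u$ with $\bL$ on $\cF_B$. Given the trace of the field on $\partial B$, the two measures agree inside $B$, so only the laws of the trace matter. Both are Gaussian, the one under $\bL$ having a flat direction. Put
\[
\mathcal S(f)=\frac1{4\pi}\int_\Omega|\nabla f|^2+\frac Q{2\pi}\int_{\partial\D}f .
\]
Up to additive constants and a common contribution from the inside of $B$, the actions of the two laws are $\mathcal S(f^u)$ and $\mathcal S(N_B\phi)$. For a smooth trace, $N_B\phi$ minimizes $\mathcal S$ among functions with that trace on $\partial B$. Hence
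\[
\mathcal S(f^u)-\mathcal S(N_B\phi)=\frac1{4\pi}\int_\Omega|\nabla(f^u-N_B\phi)|^2 .
\]
The function $f^u-N_B\phi$ vanishes on $\partial B$, and is smooth on $\partial\D$ even when the trace is a distribution. So the right side is a continuous quadratic polynomial on the space of distributions on $\partial B$. Reweighting by its negative exponential therefore turns the second law into a constant multiple of the first.

It follows that the density of $\nu^u$ with respect to $\bL$ on $\cF_B$ is $e^{-\mu A_\phi(B)}W_B^u(\phi)$, where
\begin{equation}\label{eq:Wu}
W_B^u(\phi)=C(B,u)\,\exp\Big(-\frac1{4\pi}\int_\Omega|\nabla(f^u-N_B\phi)|^2\Big)\;\E\exp\big(-\mu A_{h_\Omega+f^u}(\Omega)\big)
\end{equation}
and the expectation is over $h_\Omega$.

Let $\Phi$ be an exterior map. On the unit circle, the Cauchy--Riemann equations give $\partial_n\log|\Phi'|=|\Phi'|-1$. The condition $\partial_nf=-Q$ is therefore preserved by $f\mapsto\Phi\cdot f$, that is,
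\begin{equation}\label{eq:Ncov}
N_{\widetilde B}(\Phi\cdot\phi)=\Phi\cdot N_B\phi .
\end{equation}
Let $\Phi\cdot u$ denote the transformed function on the circle. Replacing $(B,\phi,u)$ by $(\widetilde B,\Phi\cdot\phi,\Phi\cdot u)$ changes $f^u$ to $\Phi\cdot f^u$. By conformal invariance of the Dirichlet energy, the free field and the area, it leaves the last two factors of \eqref{eq:Wu} unchanged. Taking $u=c$, we find constants $\kappa_c$, not depending on $\phi$, with
\begin{equation}\label{eq:kappac}
W_{\widetilde B}^{\,c+\Phi\cdot0}(\Phi\cdot\phi)=\kappa_c\,W_B^c(\phi).
\end{equation}

\emph{The limit.} By Proposition~\ref{P:limit}, for every smooth $u$ the densities $e^{-\mu A_\phi(B)}W_B^{c+u}$ converge in $L^1(\bL)$ to the density of $\nu$, which is positive. This proves the first assertion. Choose a sequence $c\to\infty$ along which $W_B^c\to W_B$ and $W_{\widetilde B}^{c+\Phi\cdot0}\to W_{\widetilde B}$ almost everywhere. Near $\partial\widetilde B$, the laws of $\Phi\cdot\phi$ and $\phi$ under $\bL$ have the same null sets, since both are locally equivalent to a free field. So \eqref{eq:kappac} yields a constant $\kappa\in(0,\infty)$ with
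\begin{equation}\label{eq:kappa}
W_{\widetilde B}(\Phi\cdot\phi)=\kappa\,W_B(\phi)\qquad\text{almost everywhere.}
\end{equation}

\emph{The constant.} For admissible $B\Subset B'$, consistency of the densities says that
\begin{equation}\label{eq:tower}
W_B=\bL\big[e^{-\mu A_\phi(B'\setminus B)}\,W_{B'}\ \big|\ \cF_B\big].
\end{equation}
By \eqref{eq:Ncov}, the conditional law \eqref{eq:neumann} commutes with exterior maps. Applying \eqref{eq:tower} on both sides of \eqref{eq:kappa}, we see that $\Phi$ has the same constant as its restriction to the outside of $B'$. Thus $\kappa=\kappa(\Phi)$ depends only on the restriction of $\Phi$ to the unit circle.

Every orientation preserving analytic diffeomorphism of the circle extends to an exterior map from $r\D$, for $r$ close to $1$. By \eqref{eq:kappa}, $\kappa(\Phi_1\circ\Phi_2)=\kappa(\Phi_1)\kappa(\Phi_2)$. The group of these diffeomorphisms is simple \cite{Her} and is not abelian, so every homomorphism from it to $(0,\infty)$ is trivial. Hence $\kappa=1$.
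\end{proof}

We next pass from deterministic domains to hulls. Let $E_r$ be the event that the closed metric ball $\sB_r$ around $0$ is a compact subset of $\D$. On $E_r$, let $K_r$ be its union with the components of its complement which it separates from $\partial\D$, and let $V_r=A_\phi(K_r)$. Then $(\D\setminus K_r,\phi)$ is an annular quantum surface with a distinguished outer boundary.

\begin{prop}\label{P:outer}
There is a measurable function $\cW\ge0$ of annular quantum surfaces with a distinguished boundary such that, for all $r>0$ and $F\ge0$,
\[
\bP[F(\sB_{r/3})]=\bL^\bullet\big[F(\sB_{r/3})\,e^{-\mu V_r}\,\cW(\D\setminus K_r,\phi)\,;\,E_r\big].
\]
\end{prop}

\begin{proof}
By Girsanov's theorem, $\bL^\bullet[F]$ is proportional to $\bL[e^{\gamma\phi(\sigma)}F(\phi+g)]$. Comparing with \eqref{eq:root}, there is a constant $C_0$ such that for every admissible $B\Supset\frac12\D$,
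\begin{equation}\label{eq:rootdens}
\frac{d\bP}{d\bL^\bullet}\Big|_{\cF_B}=C_0\,e^{-\mu A_\phi(B)}\,W_B(\phi).
\end{equation}

For each $\rho\in\{1-1/n:n\ge2\}$ fix a Borel version of $W_{\rho\D}$. By averaging we may take it to be rotation invariant. Let $\Psi$ map $\D\setminus K_r$ conformally onto a round annulus $\{q<|z|<1\}$, preserving the outer boundary. Let $\rho$ be the smallest of the above numbers which exceeds $q$, and define
\[
\cW=C_0\exp\big(-\mu A_{\Psi\cdot\phi}(\{q<|z|<\rho\})\big)\,W_{\rho\D}(\Psi\cdot\phi).
\]
The quantum surface determines $q$, and determines $\Psi\cdot\phi$ up to rotation. So $\cW$ is a function of the quantum surface, and this function does not involve $r$. The domain $B'=K_r\cup\Psi^{-1}(\{q<|z|<\rho\})$ is admissible, and $\Psi$ is an exterior map from $B'$ to $\rho\D$.

Fix a sequence of pairs $(B_j,B_j'')$ of admissible domains with $B_j''\Supset\frac12\D$, rich enough that on $E_r$ some pair always satisfies
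\[
K_r\subset B_j\Subset B'\Subset B_j''.
\]
Let $E^j$ be the event that $j$ is the first such index. By locality of the metric, $E^j\in\cF_{B_j}$, and on $E^j$ the objects $\sB_{r/3}$, $K_r$, $\Psi$ and $B'$ are $\cF_{B_j}$-measurable.

Work under $\bL^\bullet$ and condition on $\cF_{B_j}$, on the event $E^j$. Now $B'$ and $\Psi$ are deterministic. By \eqref{eq:neumann}, the law of the field near $\partial B'$ is absolutely continuous with respect to its law under $\bL$. Also, given the field in $B'$, the field outside $B'$ has the same conditional law as under $\bL$. Hence \eqref{eq:tower} and Lemma~\ref{L:invariant} apply: given the field in $B'$, the conditional expectation of $e^{-\mu A_\phi(B_j''\setminus B')}W_{B_j''}$ is $W_{\rho\D}(\Psi\cdot\phi)$. Using \eqref{eq:rootdens} for $B_j''$, we obtain
\[
\bP[F;E^j]=C_0\,\bL^\bullet\big[F\,e^{-\mu A_\phi(B')}\,W_{\rho\D}(\Psi\cdot\phi)\,;E^j\big]=\bL^\bullet\big[F\,e^{-\mu V_r}\,\cW\,;E^j\big].
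\]
Sum over $j$, and recall that $\bP(E_r)=1$ by Proposition~\ref{P:complete}.
\end{proof}

\subsection{Identification of the surface}

\begin{lemma}\label{L:markov}
There is a measurable $f:(0,\infty)\to[0,\infty]$ such that for all $r>0$ and $F\ge0$,
\[
\bP[F(\sB_{r/3})]=\E_\cP\big[F(\sB_{r/3})\,e^{-2V_r}f(P_r)\big].
\]
\end{lemma}

\begin{proof}
We realize the quantum disc inside a sphere. Under $\bS$, on the event $d(x,y)>1$, let $\mathcal D$ be the component containing $x$ of the complement of the closed unit ball around $y$. Let $\ell$ be its boundary length. By Proposition~\ref{P:ms} with $x$ and $y$ exchanged, $(\mathcal D,x)$ has law $\QD_\ell$ given $\ell$. By Lemma~\ref{L:plane}, the law of $\ell$ has a positive density on $(0,\infty)$. So Proposition~\ref{P:ars} gives a positive function $j$ such that $(\mathcal D,x)$ under $j(\ell)\,\bS$ has the same law as $(\D,\phi,0)$ under $\bL^\bullet$.

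For this surface, $E_r$ is the event $d(x,y)>r+1$. On it, the balls $\sB_{r/3}$ and the hulls $K_r$ around $x$ are the same in $\mathcal D$ as in $S$. Proposition~\ref{P:outer} becomes
\[
\bP[F(\sB_{r/3})]=\bS\big[F(\sB_{r/3})\,e^{-2V_r}\,\Xi\,;\,d(x,y)>r\big],
\]
where
\[
\Xi=j(\ell)\,\cW(\mathcal D\setminus K_r)\,\mathbf 1_{\{d(x,y)>r+1\}}.
\]

The variable $\Xi$ is a function of the pointed quantum surface $(S\setminus K_r,y)$, and this function does not depend on $r$. Indeed, the indicator says that the closed unit ball around $y$ in that surface is compact. When it is, $\ell$ is the perimeter of the hull of this ball, and $\mathcal D\setminus K_r$ is the complement of that hull.

By Proposition~\ref{P:ms}, we may replace $\Xi$ by $\tilde f(P_r)$, where $\tilde f(p)=\QD_p[\Xi]$. Lemma~\ref{L:plane} then gives the claim with $f(p)=\tilde f(p)/(Cp)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
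The convergence was proved after Proposition~\ref{P:limit}. Taking $F=1$ in Lemma~\ref{L:markov} and in Theorem~\ref{T:bud} gives
\[
\E_\cP\big[e^{-2V_r}f(P_r)\big]=1=\E_\cP\big[e^{-2V_r}f_*(P_r)\big]\qquad\text{for all }r>0 .
\]
As $r$ varies, $3\coth^2(\sqrt2\,r)-2$ takes every value in $(1,\infty)$. By \eqref{eq:laplace}, the Laplace transforms of $p^{1/2}f(p)$ and $p^{1/2}f_*(p)$ are finite and equal on this interval. So $f=f_*$ almost everywhere. Lemma~\ref{L:markov} and Theorem~\ref{T:bud} now show that $\sB_{r/3}$ has the same law under $\bP$ as in $\cP^h$, for every $r$. Both spaces are boundedly compact length spaces, so they have the same law.
\end{proof}

\section{The speed of Brownian motion}\label{sec:speed}

Let $X$ be hyperbolic Brownian motion started at $0$, with generator half the hyperbolic Laplacian, independent of $\phi$. Recall that $\dH(0,X_t)/t\to1/2$ almost surely. Let $\tau$ be the additive functional of $X$ with Revuz measure $A_\phi$, relative to $\vH$. Then $Z_t=X_{\tau^{-1}(t)}$. Given $\phi$, the expected total time that $Z$ spends in a set $U$ is
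\begin{equation}\label{eq:green}
\frac1\pi\int_U\log\frac1{|x|}\,A_\phi(dx).
\end{equation}

\begin{lemma}\label{L:ergodic}
There is a constant $s_0\in[0,\infty)$ such that, under $\nu$ and under $\bP$, almost surely
\[
\frac{\tau(t)}t\to\frac5{16\pi}\qquad\text{and}\qquad\frac{D_\phi(0,X_t)}t\to s_0 .
\]
\end{lemma}

\begin{proof}
First let $\phi$ have law $\nu$. We construct $X$ from i.i.d.\ Brownian paths of duration $1$ started at $0$. Let $\Phi_i$ be chosen uniformly among the M\"obius maps sending $0$ to the endpoint of the $i$th path. On the time interval $[n,n+1]$, let $X$ follow the image of the $(n+1)$st path under $\Phi_1\circ\dots\circ\Phi_n$.

Consider the shift which deletes the first path and replaces $\phi$ by $\Phi_1^{-1}\cdot\phi$. It preserves the measure. It is ergodic by Kakutani's random ergodic theorem, since $\nu$ is ergodic and the law of $\Phi_1$ is equivalent to Haar measure. By \eqref{eq:meanarea}, $\E\tau(1)=5/(16\pi)$. Birkhoff's theorem gives the first limit.

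The second limit follows from Kingman's theorem once we know that
\begin{equation}\label{eq:integrable}
\E\sup_{t\le1}D_\phi(0,X_t)<\infty .
\end{equation}
Let $B$ be the hyperbolic disc of radius $4$ around $0$. Let $\Theta(\phi)$ be the diameter of the hyperbolic unit disc in the internal $D_\phi$-metric of the hyperbolic disc $B'$ of radius $2$. The Gibbs property, Lemma~\ref{L:ineq}(ii) and monotonicity of the metric give
\[
\nu[\Theta(\phi)]\le\nu\Big[\sup_{B'}e^{\xi H_B\phi}\Big]\;\E\,\Theta(h_B).
\]
By subharmonicity and $\xi<\gamma$, the supremum is at most $1+C\,I_B(H_B\phi)$, which has finite mean by \eqref{eq:multi}. A hyperbolic disc of radius $R$ is covered by $Ce^R$ unit discs, so by invariance its expected $D_\phi$-diameter is at most $Ce^R$. The variable $\sup_{t\le1}\dH(0,X_t)$ has Gaussian tails and is independent of $\phi$. This proves \eqref{eq:integrable}.

To pass to $\bP$ we add $g$ to the field. This changes $D_\phi(0,\cdot)$ by a bounded amount, because $g$ is supported in the closure of $\frac12\D$, which has finite diameter in both metrics. It also changes $\tau$ by a bounded amount, because \eqref{eq:green} is finite for $U=\frac12\D$ and the field $\phi+g$, as $\gamma<Q$.
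\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:speed}]
By Lemma~\ref{L:ergodic}, $\tau^{-1}(t)/t\to16\pi/5$. Hence $\dH(0,Z_t)/t\to8\pi/5$, and $D_\phi(0,Z_t)/t$ converges to $s=16\pi s_0/5$.

The ball $\sB_1$ is a compact neighbourhood of $0$ in $\D$. As $|x|\to1$, the probability of hitting it from $x$ is therefore comparable to $\log(1/|x|)$, and so to $e^{-\dH(0,x)}$. This proves the last assertion.

It remains to bound $s$ from below. Fix $\theta<1/(2\sqrt2)$ and let
\[
U=\{x:\ \dH(0,x)\ge1,\ D_\phi(0,x)\le\theta\,\dH(0,x)\}.
\]
By \eqref{eq:green}, the expected time spent in $U$, given $\phi$, is at most $C\sum_{n\ge1}e^{-n}A_\phi(\sB_{\theta(n+1)})$. This is almost surely finite, by Theorem~\ref{T:main} and the volume growth in Theorem~\ref{T:bud}. If $s<8\pi\theta/5$, then $Z_t$ would lie in $U$ for all large $t$, which is impossible. Letting $\theta\uparrow1/(2\sqrt2)$ gives $s\ge2\sqrt2\pi/5$.
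\end{proof}

\section{Comments and open questions}\label{sec:open}

\paragraph*{Gauss--Bonnet.}
The constant in \eqref{eq:meanarea} can be checked heuristically against the discrete theory. By \cite{BL}, $\mathbb T_\lambda$ is the local limit of uniform triangulations with $2N$ faces and genus $\theta N$, for an explicit $\theta=\theta(\lambda)$. Expanding their formula gives $\theta(\lambda_n)\sim4/(15n^4)$. One unit of volume in $\cP^h$ stands for $3n^4$ vertices, and so accounts for genus $4/5$. By Gauss--Bonnet it should occupy hyperbolic area $16\pi/5$, in agreement with \eqref{eq:meanarea}.

\paragraph*{The discrete speed near criticality.}
Our theorems concern the scaling limit, and we do not prove that the discrete walks converge. Time should scale like volume, so Theorem~\ref{T:speed} suggests that the speed on $\mathbb T_{\lambda_n}$ is asymptotic to a constant times $n^{-3}$. In the parametrization of \cite{ANR}, we conjecture that the speed is asymptotic to a constant times $(\alpha-2/3)^{3/2}$ as $\alpha\downarrow2/3$.

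\paragraph*{The half plane.}
We expect the near-critical limit of the maps of \cite{AR,ANR} to be a Liouville field with boundary value $+\infty$ on one arc of the circle, and with a free boundary, weighted exponentially by its length, on the other. The proof of Lemma~\ref{L:invariant} needs a further idea there, since a group of diffeomorphisms fixing the endpoints of an arc has nontrivial characters.

\paragraph*{Finer behaviour.}
Is the inequality $s\ge2\sqrt2\pi/5$ strict? This would be a dimension drop for harmonic measure on $\cP^h$. Does the heat kernel at the root decay like $\exp(-t^{1/3+o(1)})$, as the return probabilities in \cite{ANR} do?

\begin{thebibliography}{99}\small
\bibitem{AHK} S. Albeverio and R. H{\o}egh-Krohn. The Wightman axioms and the mass gap for strong interactions of exponential type in two-dimensional space-time. \emph{J. Funct. Anal.} 16, 1974.
\bibitem{ARS} M. Ang, G. Remy and X. Sun. FZZ formula of boundary Liouville CFT via conformal welding. \emph{J. Eur. Math. Soc.} 27, 2025.
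\bibitem{ARS2} M. Ang, G. Remy and X. Sun. The moduli of annuli in random conformal geometry. arXiv:2203.06590.
\bibitem{AHNR} O. Angel, T. Hutchcroft, A. Nachmias and G. Ray. Unimodular hyperbolic triangulations: circle packing and random walk. \emph{Invent. Math.} 206, 2016.
\bibitem{ANR} O. Angel, A. Nachmias and G. Ray. Random walks on stochastic hyperbolic half planar triangulations. \emph{Random Structures Algorithms} 49, 2016.
\bibitem{AR} O. Angel and G. Ray. Classification of half-planar maps. \emph{Ann. Probab.} 43, 2015.
\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem{BP} N. Berestycki and E. Powell. \emph{Gaussian Free Field and Liouville Quantum Gravity}. Cambridge University Press, 2025.
\bibitem{Bud} T. Budzinski. The hyperbolic Brownian plane. \emph{Probab. Theory Related Fields} 171, 2018.
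\bibitem{BL} T. Budzinski and B. Louf. Local limits of uniform triangulations in high genus. \emph{Invent. Math.} 223, 2021.
\bibitem{Cur} N. Curien. Planar stochastic hyperbolic triangulations. \emph{Probab. Theory Related Fields} 165, 2016.
\bibitem{CLG1} N. Curien and J.-F. Le Gall. The Brownian plane. \emph{J. Theoret. Probab.} 27, 2014.
\bibitem{CLG2} N. Curien and J.-F. Le Gall. The hull process of the Brownian plane. \emph{Probab. Theory Related Fields} 166, 2016.
\bibitem{DFGPS} J. Dub\'edat, H. Falconet, E. Gwynne, J. Pfeffer and X. Sun. Weak LQG metrics and Liouville first passage percolation. \emph{Probab. Theory Related Fields} 178, 2020.
\bibitem{GRV} C. Garban, R. Rhodes and V. Vargas. Liouville Brownian motion. \emph{Ann. Probab.} 44, 2016.
\bibitem{GM1} E. Gwynne and J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223, 2021.
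\bibitem{GM2} E. Gwynne and J. Miller. Conformal covariance of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.
\bibitem{GMS} E. Gwynne, J. Miller and S. Sheffield. The Tutte embedding of the Poisson--Voronoi tessellation of the Brownian disk converges to $\sqrt{8/3}$-Liouville quantum gravity. \emph{Comm. Math. Phys.} 374, 2020.
\bibitem{Her} M. R. Herman. Sur le groupe des diff\'eomorphismes $\R$-analytiques du tore. In \emph{Differential Topology and Geometry}, Lecture Notes in Math. 484, Springer, 1975.
\bibitem{LG1} J.-F. Le Gall. Brownian disks and the Brownian snake. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55, 2019.
\bibitem{LG2} J.-F. Le Gall. Geodesic stars in random geometry. \emph{Ann. Probab.} 50, 2022.
\bibitem{MS1} J. Miller and S. Sheffield. Liouville quantum gravity and the Brownian map I: the QLE$(8/3,0)$ metric. \emph{Invent. Math.} 219, 2020.
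\bibitem{MS2} J. Miller and S. Sheffield. Liouville quantum gravity and the Brownian map II: geodesics and continuity of the embedding. \emph{Ann. Probab.} 49, 2021.
\bibitem{MS3} J. Miller and S. Sheffield. Liouville quantum gravity and the Brownian map III: the conformal structure is determined. \emph{Probab. Theory Related Fields} 179, 2021.
\bibitem{Pre} C. J. Preston. A generalization of the FKG inequalities. \emph{Comm. Math. Phys.} 36, 1974.
\bibitem{RV} R. Rhodes and V. Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.} 11, 2014.
\bibitem{Sh} A. Shamov. On Gaussian multiplicative chaos. \emph{J. Funct. Anal.} 270, 2016.
\bibitem{ZZ} A. Zamolodchikov and Al. Zamolodchikov. Liouville field theory on a pseudosphere. arXiv:hep-th/0101152.
\end{thebibliography}

\end{document}
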